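# Steinberg congruences, Serre's $p$-adic Jacquet–Langlands question, and spin Galois representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every definite reductive group and every prime $p$, the automorphic forms that are Steinberg at $p$ are Zariski dense in the completed Hecke algebra. We deduce that, for a Shimura variety of Hodge type, three objects have the same completed Hecke algebra: its completed cohomology, its holomorphic modular forms, and the $p$-adic automorphic forms on a definite inner form. The same holds in abelian type whenever the basic locus is uniformized. As an application, we remove the Steinberg hypothesis from Kret and Shin's existence theorem for $\mathrm{GSpin}_{2n+1}$-valued Galois representations attached to $\mathrm{GSp}_{2n}/\mathbb Q$, and extend it to torsion classes and to holomorphic forms of any weight.

## 1. Introduction

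### 1.1. Previous results

Serre [Se2] proved that mod $p$ modular forms have the same Hecke eigensystems as mod $p$ automorphic forms on the quaternion algebra ramified at $p$ and $\infty$. Ghitza [Gh], Goldring–Koskivirta [GK] and Terakado–Yu [TY] extended this to Shimura varieties of Hodge type with good reduction. Reppen [Re] extended it to other Hecke-stable subschemes. All these results concern coherent cohomology mod $p$. Two larger problems lie behind them.

**The $p$-adic correspondence.** Serre asked for a $p$-adic analogue. Howe [Ho] proved one for $\mathrm{GL}_2$, as an isomorphism of completed Hecke algebras. Emerton [Em] and Emerton–Paškūnas [EP] obtained transfers by combining density theorems with classical functoriality, where that is available. Fintzen–Shin [FS] proved density of supercuspidal forms on definite groups.

**Galois representations.** Serre also asked for Galois representations, and Gross [Gr] conjectured their existence for definite groups. For $\mathrm{GSp}_{2n}$ they should take values in $\mathrm{GSpin}_{2n+1}$. For general $n$, Kret–Shin [KS1] constructed them for cohomological cusp forms with a Steinberg component. They write that "significant work and ideas would be needed" to remove this hypothesis. Taïbi [Ta] treated certain forms of level one. For torsion classes, Scholze [Sc] constructed the $(2n+1)$-dimensional representation, which does not determine the spin lift.

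### 1.2. Notation

Fix any prime $p$ and an isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$. Let $G$ be a connected reductive $\mathbb Q$-group that is not a torus. Write $Z$ for its centre and $A_G$ for its maximal split central torus. We always assume:

> $(G/A_G)_{\mathbb R}$ has an anisotropic maximal torus.

For Shimura data this is the condition $G=G^c$ of [Re], and it is automatic in Hodge type. Call $G$ *definite* if $G(\mathbb R)/A_G(\mathbb R)$ is compact.

A *companion* of $G$ is an inner twist $G'$ with an isomorphism $G'_{\mathbb A_f^p}\cong G_{\mathbb A_f^p}$ that, at each prime, agrees with the twist up to an inner automorphism. Fix a compact open subgroup $K^p\subset G(\mathbb A_f^p)$. Companions share the algebra
$$\mathcal H=\mathbb Z_p[K^p\backslash G(\mathbb A_f^p)/K^p].$$

A family $\mathcal F$ of topological $\mathcal H$-modules defines a topology on $\mathcal H$: the coarsest one making all maps $t\mapsto tm$ continuous. Let $\mathbb T(\mathcal F)$ be the Hausdorff completion. Write $\mathcal F\preceq\mathcal F'$ if the $\mathcal F$-topology is coarser than the $\mathcal F'$-topology.

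Fix finitely many affine hyperplanes in the weight space of $G^{\rm der}$, including the walls of the dominant chamber. An irreducible algebraic representation $\xi$ is *generic* if its highest weight avoids them. Let $\Pi_\xi$ be the discrete series packet with the infinitesimal and central characters of $\xi$.

We use four families.

- For definite $I$, $\mathcal A(I)$ is the Banach space $C(Y,\mathbb Q_p)$, where $Y=I(\mathbb Q)\backslash I(\mathbb A_f)/K^p$.
- $\mathrm{St}(G)$ consists of the finite-dimensional $\overline{\mathbb Q}_p$-spaces $(\pi_f^p)^{K^p}$. Here $\pi$ is cuspidal, $\pi_p$ is an unramified twist of the Steinberg representation, and $\pi_\infty\in\Pi_\xi$ for a generic $\xi$.
- For a Shimura datum $(G,X)$, $\widetilde H_c(G)$ consists of the discrete modules $\varinjlim_{K_p}H^i_c(\mathrm{Sh}_{K^pK_p},\mathbb Z/p^n)$, for all $i$ and $n$.
- $\mathcal M(G)$ consists of the spaces of holomorphic modular forms over $\mathbb C_p$, of all levels $K^pK_p$ and all vector-valued weights.

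For Shimura varieties we take $K^p$ neat. In Hodge type we take it inside a principal symplectic congruence subgroup of level at least 3.

### 1.3. New results

**Theorem A.**

1. For every definite group $I$, we have $\mathbb T(\mathcal A(I))=\mathbb T(\mathrm{St}(I))$.
2. Companions have the same family $\mathrm{St}$. This family is unchanged if we prescribe the member $\pi_\infty$ of each packet $\Pi_\xi$.

Part (1) is the main new point. It holds for all $p$ and all types, including exceptional ones. Part (2) follows from Kottwitz's simple stable trace formula.

In abelian type we use the following consequence of *basic uniformization* in the sense of [Ha].

> **(U)** There is a definite companion $I$ with the following property. Over each rank-one geometric point of the basic locus, the fibre of the Hodge–Tate map $\varprojlim_K\mathrm{Sh}_K\to\mathrm{Fl}$ is $G(\mathbb A_f^p)$-equivariantly the profinite set $I(\mathbb Q)\backslash I(\mathbb A_f)$.

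Basic uniformization is classical for Siegel varieties. It is known in abelian type for odd unramified $p$; see [Sh, Ha]. According to [DHKZ, §1.3], the work of Shen–Wu [SW] establishes it for all odd $p$.

**Theorem B.** Let $(G,X)$ be of Hodge type, with $p$ arbitrary, or of abelian type satisfying (U). Then $G$ has a definite companion. For every definite companion $I$, the identity of $\mathcal H$ induces topological isomorphisms
$$\mathbb T(\widetilde H_c(G))=\mathbb T(\mathcal M(G))=\mathbb T(\mathrm{St}(G))=\mathbb T(\mathcal A(I)).$$

No nilpotent ideal or localization is needed. In particular, Shimura varieties as in Theorem B whose groups are companions have the same completed Hecke algebra, even if their dimensions differ.

For $G$ definite or as in Theorem B, write $\mathbb T$ for this algebra. Let $S\ni p$ be a finite set of primes outside which $K^p$ is a product of hyperspecial subgroups. Let $\mathbb T^S\subset\mathbb T$ be the closure of the spherical algebra $\mathcal H^S$.

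Now let $H$ be $\mathrm{GSp}_{2n}$ with $n\ge2$, or split $\mathrm{GSO}_{2n}$ with $n\ge4$ even. Its dual group $\widehat H$ is $\mathrm{GSpin}_{2n+1}$ or $\mathrm{GSpin}_{2n}$. We normalize Satake parameters $c_v$ by twisting by $|\mathrm{sim}|^{n(n+1)/4}$ or $|\mathrm{sim}|^{n(n-1)/4}$, respectively.

**Theorem C.** Let $G$ be an inner form of $H$ over $F=\mathbb Q$, or of $\mathrm{Res}_{F/\mathbb Q}H^{\rm ad}$ with $F$ totally real. Assume $G$ is definite or as in Theorem B. Let $S$ also contain $2$ and the primes ramified in $F$.

For $k=\overline{\mathbb Q}_p$ or $\overline{\mathbb F}_p$, and every continuous homomorphism $\lambda:\mathbb T^S\to k$, there is a continuous representation
$$\rho_\lambda:\mathrm{Gal}(\overline F/F)\to\widehat H(k),$$
unramified outside $S$, such that $\rho_\lambda(\mathrm{Frob}_v)^{\rm ss}$ is conjugate to $c_v(\lambda)$ for all $v$ outside $S$.

**Corollary D.** For every $n\ge2$ and every $p$, there are $\mathrm{GSpin}_{2n+1}$-valued Galois representations, matching almost all Satake parameters, for:

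- every cohomological cuspidal representation of $\mathrm{GSp}_{2n}(\mathbb A_{\mathbb Q})$;
- every holomorphic Siegel eigenform, of any weight and level;
- every eigensystem in the mod $p$ Betti cohomology of a Siegel variety;
- every $p$-adic or mod $p$ eigenform on a definite inner form of $\mathrm{GSp}_{2n}$.

Theorems A and B do not use Arthur's endoscopic classification. Theorem C and Corollary D use [KS1, KS2] and inherit their dependence on it. We prove nothing about $\rho_\lambda$ at places in $S$. For $F\ne\mathbb Q$ we treat only trivial central character.

## 2. Iwasawa ranks and algebraic representations

Let $\mathbf H$ be an adjoint semisimple $\mathbb Q_p$-group of dimension $\delta>0$. Let $L/\mathbb Q_p$ be finite, with ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbb F$.

Let $W_k\subset L[\mathbf H]$ be the space of polynomials of degree at most $k$ in the matrix entries of the adjoint representation. It is stable under translations, and $\dim W_k\sim ck^\delta$ with $c>0$.

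For compact open $K\subset\mathbf H(\mathbb Q_p)$, put $R_K=\mathcal O[[K]][1/p]$. Choose a uniform open normal subgroup $K'$, and let $D$ be the skew field of fractions of $R_{K'}$. For a finitely generated $R_K$-module $N$, put
$$\operatorname{rk}_KN=[K:K']^{-1}\dim_D(D\otimes_{R_{K'}}N).$$
This is independent of $K'$. The product $\operatorname{vol}(K)\operatorname{rk}_KN$ does not change when $K$ shrinks.

**Proposition 2.1.** We have
$$\dim(W_k\otimes N)_K=\operatorname{rk}_K(N)\dim W_k+O(k^{\delta-1}).$$

This is a weight-aspect analogue of Harris's estimate in the level aspect (see [CE]). Fu [Fu] proved sharper weight-aspect estimates for products of $\mathrm{SL}_2$.

*Proof.* Put $K'_n=(K')^{p^n}$. Let $W_k^\circ$ be the lattice of functions in $W_k$ that are $\mathcal O$-valued on $K'$.

*Step 1: there is $n$ with $p^n=O(k)$ such that $W_k^\circ/\varpi$ embeds in the space of functions $K'/K'_n\to\mathbb F$.*

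The group $\mathbf H$ is unirational over $\mathbb Q_p$ [Bo, 18.2]. Restrict a dominant rational parametrization to a suitable affine subspace, and translate. This gives a rational map $\varphi:\mathbb A^\delta\dashrightarrow\mathbf H$ that is étale at $0$, with $\varphi(0)=1$.

Write the entries of $\mathrm{Ad}\circ\varphi$ as $P_{ij}/Q$, with all degrees at most $e$ and $Q(0)=1$. After rescaling the variables, we have $Q(\mathbb Z_p^\delta)\subset1+p\mathbb Z_p$ and $\varphi(\mathbb Z_p^\delta)\subset K'$. By the inverse function theorem, there is $c_0$ with
$$\varphi(p^m\mathbb Z_p^\delta)\supset K'_{m+c_0}\qquad(m\ge0).$$

Let $f\in W_k^\circ$. The polynomial $Q^k\cdot(f\circ\varphi)$ has degree at most $ek$ and is $\mathcal O$-valued on $\mathbb Z_p^\delta$. It is therefore an $\mathcal O$-linear combination of products of binomials $\binom{x_i}{j}$ with $j\le ek$.

Take the least $m$ with $p^m>ek$. These binomials are constant mod $p$ on $p^m\mathbb Z_p$. Hence $f$ is constant mod $p$ on $K'_{m+c_0}$. Applying this to the translates of $f$ proves Step 1.

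*Step 2: the proposition holds if $\operatorname{rk}_KN=0$.*

Over $R_{K'}$, such an $N$ is a quotient of a finite sum of modules $R_{K'}/R_{K'}a$ with $a\neq0$. So it suffices to show that every nonzero $a\in R_{K'}$ has corank $O(k^{\delta-1})$ on $W_k$.

Scale $a$ so that it is integral with nonzero reduction $\bar a$. Its corank on $W_k$ is at most $\dim\ker(\bar a\mid W_k^\circ/\varpi)$. By Step 1, this is at most the corank of $\bar a$ on $\mathbb F[K'/K'_n]$.

We have $\operatorname{gr}\mathbb F[[K']]=\mathbb F[X_1,\dots,X_\delta]$ [DDMS, 7.24]. So the last corank is at most
$$\dim\mathbb F[X_1,\dots,X_\delta]/(\operatorname{gr}\bar a,X_1^{p^n},\dots,X_\delta^{p^n})=O(p^{n(\delta-1)}).$$
The final bound follows by taking a leading monomial of $\operatorname{gr}\bar a$.

*Step 3: the general case.*

A finite normal subgroup of $K$ is centralized by an open, hence Zariski dense, subgroup. It is therefore trivial, since $\mathbf H$ is adjoint. Ardakov–Brown [AB, Theorem A] prove that $\mathbb F[[K]]$ is then a prime ring.

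It follows that $\mathcal O[[K]]$ and $R_K$ are prime. Thus the Artinian localization $\mathcal Q=D\otimes_{R_{K'}}R_K$ is simple. In particular, a finitely generated $\mathcal Q$-module is determined by its dimension over $D$.

Replacing $N$ by a direct sum of copies of itself, we may assume $\mathcal Q\otimes N\cong\mathcal Q^s$, where $s=\operatorname{rk}_KN$. Clearing denominators gives a map $R_K^s\to N$ whose cokernel has rank zero. Step 2 now gives the upper bound in the proposition.

For the lower bound, choose a surjection $R_K^h\to N$. Apply the upper bound to its kernel and use right exactness of coinvariants. ∎

## 3. Steinberg forms are dense

Let $G^1\subset G(\mathbb Q_p)$ be the common kernel of the characters $|\chi|$, for $\chi$ a $\mathbb Q_p$-rational character. An *unramified* character of $G(\mathbb Q_p)$ is one that is trivial on $G^1$. Put $Z^1=Z(\mathbb Q_p)\cap G^1$.

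Let $\sigma$ run through the finitely many $G^1$-orbits of facets in the reduced building. Write $G_\sigma\subset G^1$ for the stabilizer and $\varepsilon_\sigma$ for its orientation character. Put
$$f_p=\sum_\sigma(-1)^{\dim\sigma}\operatorname{vol}(G_\sigma)^{-1}\varepsilon_\sigma\mathbf 1_{G_\sigma}.$$
Up to conjugating its summands and scaling, this is Kottwitz's Euler–Poincaré function [K2], restricted to $G^1$. By Serre's theorem on the Euler–Poincaré measure [Se1, §3],
$$f_p(1)\neq0.\tag{1}$$

For an admissible smooth representation $N$, contractibility of the building gives
$$\mathrm{EP}(N):=\operatorname{tr}(f_p\mid N)=\sum_\sigma(-1)^{\dim\sigma}\dim\operatorname{Hom}_{G_\sigma}(\varepsilon_\sigma,N)=\sum_i(-1)^i\dim\operatorname{Ext}^i_{G^1}(1,N).$$

**Lemma 3.1.** Let $\pi$ be a discrete automorphic representation with $\pi_\infty\in\Pi_\xi$ and $\xi$ generic. Let $r$ be the $\mathbb Q_p$-rank of $G^{\rm ad}$. Then $\mathrm{EP}(\pi_p)=(-1)^r$ if $\pi_p$ is an unramified twist of Steinberg, and $\mathrm{EP}(\pi_p)=0$ otherwise.

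*Proof.* The map $G^{\rm sc}(\mathbb Q_p)\to G^1$ has finite kernel and compact abelian cokernel. So the Ext groups above are the $G^1$-invariants in $H^i(G^{\rm sc}(\mathbb Q_p),\pi_p)$.

The restriction of $\pi_p$ to $G^{\rm sc}(\mathbb Q_p)$ is a finite sum of conjugate irreducible unitary representations. Suppose it has nonzero cohomology. By Casselman's theorem [BW, XI.3] and the Künneth formula, its constituents are trivial or Steinberg on each simple factor.

If they were trivial on an isotropic factor, strong approximation would make $\pi$ trivial on the adelic points of a $\mathbb Q$-simple factor of $G^{\rm sc}$. This is impossible because $\xi$ has regular highest weight.

Hence $\pi_p=\mathrm{St}\otimes\chi$ for a character $\chi$. Its $G^{\rm sc}(\mathbb Q_p)$-cohomology is $\chi$, placed in degree $r$. Taking $G^1$-invariants proves the lemma. ∎

**Proof of Theorem A(1).** Take $G=I$. The ideals
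$$J(K,n)=\operatorname{Ann}_{\mathcal H}C(Y/K,\mathbb Z/p^n),\qquad K\subset I(\mathbb Q_p)\text{ compact open},$$
define the $\mathcal A(I)$-topology. So $\mathbb T(\mathcal A(I))$ is profinite, and it acts faithfully on $\Pi=C(Y,L)$. We choose $L$ to split $I_{\mathbb Q_p}$.

For an algebraic representation $V$, put $\mathcal S(V)=\varinjlim_K\operatorname{Hom}_K(V,\Pi)$. If $V$ is irreducible, the theory of algebraic modular forms [Gr] gives
$$\mathcal S(V)\otimes_L\overline{\mathbb Q}_p=\bigoplus_{\pi_\infty\cong V}m(\pi)\,\pi_p\otimes(\pi_f^p)^{K^p}.\tag{2}$$
We therefore have a continuous map
$$\mathbb T(\mathcal A(I))\longrightarrow\prod_{E\in\mathrm{St}(I)}\operatorname{End}(E).$$
Its source is compact, so it suffices to prove that it is injective. Fix a nonzero $t\in\mathbb T(\mathcal A(I))$.

*Choice of central character.* The group $I(\mathbb Q)$ is discrete and cocompact in $I(\mathbb A_f)$. So each compact open $K\supset Z^1$ acts on $Y$ with finitely many orbits and finite stabilizers. Thus $\Pi|_K$ is a direct summand of some $C(K,L)^h$.

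Polynomial functions are dense in $C(K,L)$. Hence the $Z^1$-eigenspaces $\Pi_\omega$, for $\omega$ an algebraic character of $Z$, span a dense subspace of $\Pi$. Choose $\omega$ with $t\Pi_\omega\ne0$. Choose an irreducible algebraic representation $V_0$ with central character $\omega$.

Put $\mathbf H=I^{\rm ad}_{\mathbb Q_p}$, so that $K/Z^1$ is open in $\mathbf H(\mathbb Q_p)$. Let $M$ be the continuous dual of $\Pi_\omega\otimes V_0^\vee$. It is a finitely generated projective $R_{K/Z^1}$-module, because $C(K,L)_\omega\otimes V_0^\vee\cong C(K/Z^1,L)^{\dim V_0}$.

The submodule $t^*M$ is nonzero, so it has positive rank. Consequently there is $c_t>0$, independent of $K$, such that
$$\operatorname{rk}_{K/Z^1}(t^*M)=c_t/\operatorname{vol}(K).$$

*The Euler characteristic.* Let $\varepsilon:K/Z^1\to\{\pm1\}$ be a character. The space $\operatorname{Hom}_K(\varepsilon\otimes V_0\otimes W_k,\Pi)$ is dual to $(\varepsilon\otimes W_k\otimes M)_K$. The kernel of $t$ on it is dual to the same space with $M/t^*M$ in place of $M$. By Proposition 2.1, the rank of $t$ on it is
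$$c_t\operatorname{vol}(K)^{-1}\dim W_k+O(k^{\delta-1}).$$
Take $(K,\varepsilon)=(G_\sigma,\varepsilon_\sigma)$ and sum with signs:
$$\mathrm{EP}\bigl(t\,\mathcal S(V_0\otimes W_k)\bigr)=c_tf_p(1)\dim W_k+O(k^{\delta-1}).\tag{3}$$

*Discarding nongeneric weights.* Let $u$ be the absolute rank of $\mathbf H$. An irreducible constituent $V$ of $V_0\otimes W_k$ has central character $\omega$ and highest weight of size $O(k)$. Since $W_k\subset L[\mathbf H]$, its multiplicity is at most $\dim V_0\dim V$.

Weyl's formula gives $(\dim V)^2=O(k^{\delta-u})$, and only $O(k^{u-1})$ of these $V$ are nongeneric. Moreover, $|\mathrm{EP}(t\,\mathcal S(V))|=O(\dim V)$, because
$$\dim\operatorname{Hom}_K(\varepsilon\otimes V,\Pi)\le|Y/K|\dim V.$$
So the nongeneric constituents contribute $O(k^{\delta-1})$ to (3).

By (1) and (3), some generic $V$ has $\mathrm{EP}(t\,\mathcal S(V))\ne0$. By (2), this number equals
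$$\sum_{\pi_\infty\cong V}m(\pi)\,\mathrm{EP}(\pi_p)\operatorname{rank}\bigl(t\mid(\pi_f^p)^{K^p}\bigr).$$
Lemma 3.1 now shows that $t$ is nonzero on a member of $\mathrm{St}(I)$. ∎

## 4. Transfer of Steinberg forms

This section follows the method of Kottwitz [K2]; see also [La] and [KS1, §6]. Let $G^*$ be the quasi-split inner form of $G$.

For generic $\xi$, for $\tau\in\Pi_\xi$, and for $f\in C_c^\infty(G(\mathbb A_f^p))$, put
$$S^G_\tau(f)=\sum_\pi m(\pi)\operatorname{tr}\pi_f^p(f).$$
The sum is over cuspidal $\pi$ with $\pi_\infty=\tau$ and $\pi_p$ an unramified twist of Steinberg. It has finitely many nonzero terms.

**Proposition 4.1.** There is a constant $c(G,\tau)\neq0$ such that
$$S^G_\tau(f)=c(G,\tau)\sum_\gamma a_\xi(\gamma)\,SO_\gamma(f).$$
Here $\gamma$ runs over the stable elliptic semisimple classes of $G^*(\mathbb Q)$, and $SO_\gamma$ is the stable orbital integral with Kottwitz signs. The function $a_\xi$ depends only on $G^*$, $p$ and $\xi$.

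*Proof.* Let $f_\tau$ be a pseudo-coefficient of $\tau$. Apply the invariant trace formula to $\phi=f f_pf_\tau$, with the character of $A_G(\mathbb R)^0$ fixed by $\xi$.

*Spectral side.* Since $\xi$ has regular highest weight, every essentially unitary irreducible representation with its infinitesimal character is a discrete series [SR]. So $f_\tau$ has trace $1$ on $\tau$ and trace $0$ on every other such representation.

It has trace zero on properly induced representations. It therefore has trace zero on each constituent of a unitarily induced one. By [Ar, §7], the spectral side is the trace of $\phi$ on the discrete spectrum.

Discrete representations that are tempered at infinity are cuspidal, by Wallach's theorem. Lemma 3.1 thus identifies the spectral side with $(-1)^rS^G_\tau(f)$.

*Geometric side.* By [K2, Theorem 2], the orbital integrals of $f_p$ vanish except at elliptic semisimple elements of $G^1$. At those elements they equal a nonzero constant, if connected centralizers carry their Euler–Poincaré measures.

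Both $f_p$ and $f_\tau$ are cuspidal, so only the elliptic terms remain [Ar, §7]. Their pre-stabilization is
$$\operatorname{Tam}(G)\sum_\gamma|\pi_0(G^*_\gamma)(\mathbb Q)|^{-1}\sum_{\kappa\in\mathfrak K(I_\gamma/\mathbb Q)}O^\kappa_\gamma(\phi),$$
where $I_\gamma$ is the connected centralizer. See [K1, §9], and [La] when $G^{\rm der}$ is not simply connected.

Only classes $\gamma$ elliptic at $p$ contribute. For these, the invariants of the decomposition group at $p$ in $Z(\widehat I_\gamma)/Z(\widehat G)$ are finite. Hence $\mathfrak K(I_\gamma/\mathbb Q)$ injects into $\mathfrak K(I_\gamma/\mathbb Q_p)$.

By [K2, Theorem 1], the absolute values of Euler–Poincaré measures are compatible under inner twisting, and their signs change by Kottwitz signs. The signed orbital integrals of $f_p$ are therefore constant on a stable class. Thus all terms with $\kappa\ne1$ vanish.

The remaining term is $SO_\gamma(f)\,SO_\gamma(f_p)\,SO_\gamma(f_\tau)$. Elliptic classes transfer to every local inner form. Up to a nonzero constant, the factor $SO_\gamma(f_p)$ is the common signed orbital integral times $|\mathfrak K(I_\gamma/\mathbb Q_p)|$, which is independent of the inner form.

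Finally, $SO_\gamma(f_\tau)$ vanishes unless $\gamma$ is $\mathbb R$-elliptic. In that case it is a nonzero constant times $\operatorname{tr}\xi(\gamma^{-1})$, divided by the signed volume of the compact-modulo-centre inner form of $I_\gamma$ [K3, Lemma 3.1]. Up to the constant, this too is independent of $G$ and $\tau$. ∎

**Proof of Theorem A(2).** For companions $G$ and $G'$, and any members $\tau,\tau'$ of their packets for $\xi$, the distributions $S^G_\tau$ and $S^{G'}_{\tau'}$ are nonzero multiples of each other. Now apply linear independence of characters. ∎

**Corollary 4.2.** The $\mathcal H^S$-eigensystem of a nonzero member of $\mathrm{St}(G)$ occurs in a cuspidal representation of $G^*$ that is unramified outside $S$, is a twist of Steinberg at $p$, and is a discrete series of the same weight at infinity.

*Proof.* Take $f=f_Sf^S$, where $f_S$ is the characteristic function of the level at $S\setminus\{p\}$ and $f^S$ is spherical. Then $f^S\mapsto S^G_\tau(f)$ is a sum of eigensystems with positive coefficients.

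Choose a transfer $f_S^*$ of $f_S$ to $G^*$ [Wa]; see [K2, §3] for matching at singular classes. Proposition 4.1 makes our sum a multiple of $S^{G^*}_{\tau^*}(f_S^*f^S)$. Linear independence of eigensystems gives the result. ∎

## 5. Shimura varieties

Let $(G,X)$ be as in Theorem B. By Theorem A, it suffices to prove, for one definite companion $I$, that
$$\mathrm{St}(G)\preceq\mathcal M(G)\preceq\mathcal A(I),\qquad\mathrm{St}(G)\preceq\widetilde H_c(G)\preceq\mathcal A(I).\tag{4}$$

### 5.1. The lower bounds

By Theorem A(2), we may prescribe $\pi_\infty$ to be a holomorphic discrete series. Hence $\mathrm{St}(G)\preceq\mathcal M(G)$.

Cuspidal cohomology injects into compactly supported cohomology, by Borel's theorem. So the other lower bound follows from the next lemma.

**Lemma 5.1.** Let $V$ be an algebraic representation over $\overline{\mathbb Q}_p$. Every simple $\mathcal H\otimes\overline{\mathbb Q}_p$-subquotient $E$ of $H^i_c(\mathrm{Sh}_{K^pK_p},V)$ satisfies $E\preceq\widetilde H_c(G)$.

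*Proof.* Choose a $K_p$-stable lattice $V^\circ$ in a model of $V$ over a finite extension of $\mathbb Q_p$. The Hochschild–Serre spectral sequence of the tower gives the finite module $H^i_c(\mathrm{Sh}_{K^pK_p},V^\circ/p^m)$ a filtration with $i+1$ steps.

Each graded piece is represented by finitely many continuous cochains with values in the discrete module $\widetilde H_c\otimes V^\circ$. So some two-sided ideal $J_m$, open for the $\widetilde H_c$-topology, kills all the graded pieces.

For $t\in J_m$, the operator $t^{i+1}$ is then divisible by $p^m$ on integral cohomology modulo torsion. Hence
$$|\operatorname{tr}(tt'\mid E)|\le|p|^{m/(i+1)}\qquad(t\in J_m,\ t'\in\mathcal H).$$
The image of $\mathcal H$ spans $\operatorname{End}(E)$, and the trace pairing is perfect. So the image of $J_m$ in $\operatorname{End}(E)$ tends uniformly to zero as $m\to\infty$. ∎

### 5.2. Evaluation on one Hecke orbit

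The idea here is Serre's, in the form used by Howe. Put $\mathrm{Sh}(\mathbb C_p)=\varprojlim_K\mathrm{Sh}_K(\mathbb C_p)$.

The Hodge–Tate map $\pi_{\rm HT}$ is $G(\mathbb A_f^p)$-invariant and $G(\mathbb Q_p)$-equivariant. Automorphic bundles attached to representations of the Levi subgroup are equivariantly pulled back along it. See [CS, Theorem 2.1.3], and [BP, §4.4] in abelian type.

**Lemma 5.2.** There exist a definite companion $I$, a nonempty open and closed $G(\mathbb A_f^p)$-stable subset $Y_0\subset I(\mathbb Q)\backslash I(\mathbb A_f)$, and a continuous equivariant map $\theta:Y_0\to\mathrm{Sh}(\mathbb C_p)$ whose image lies in one fibre of $\pi_{\rm HT}$.

*Proof.* Under (U) this is immediate. Assume that $(G,X)$ is of Hodge type.

By weak approximation, choose a maximal torus $T\subset G$ that is elliptic at $p$ and $\infty$. Choose a special point $x$ for $T$. Its CM abelian variety has good reduction $A_0$ over $\overline{\mathbb F}_p$.

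Let $I$ be the $\mathbb Q$-group of self-quasi-isogenies of $A_0$ that preserve the realizations of the Hodge tensors. It contains $T$, and it is definite by positivity of the Rosati involution. The Tate theorem of Kisin–Madapusi Pera–Shin [KMS, Theorem 6] says that, for $\ell\neq p$, the level structure identifies $I_{\mathbb Q_\ell}$ with the centralizer in $G_{\mathbb Q_\ell}$ of a sufficiently divisible power of Frobenius.

By the theory of complex multiplication, such a power lies in $T(\mathbb Q)$. Its image in $(T/Z)(\mathbb Q)$ generates a bounded subgroup at every place, so it has finite order. A further power is therefore central, and $I_{\mathbb A_f^p}\cong G_{\mathbb A_f^p}$.

These isomorphisms are the identity on $T$. So $(I,T)$ and $(G,T)$ have the same root datum, and there is a $\overline{\mathbb Q}$-isomorphism $I\to G$ that is the identity on $T$. Any two such isomorphisms differ by an inner automorphism. This applies to its Galois conjugates and to the local isomorphisms above. Thus $I$ is a companion of $G$.

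Let $\mathcal R$ be the infinite-level Rapoport–Zink space of the polarized $p$-divisible group $A_0[p^\infty]$. The group $I(\mathbb Q_p)$ acts continuously on it. Serre–Tate theory gives a continuous, Hecke-equivariant, $I(\mathbb Q)$-invariant map [CS, §4]
$$\Theta:\mathcal R(\mathbb C_p)\times\mathrm{GSp}(\mathbb A_f^p)\longrightarrow\mathrm{Sh}_{\mathrm{GSp}}(\mathbb C_p),$$
with $x=\Theta(z,1)$ for some $z$. Define $\theta(j,g)=\Theta(jz,g)$ on $I(\mathbb Q)\backslash I(\mathbb A_f)$.

Let $Y_0$ be the closure of the image of $G(\mathbb A_f^p)$. It is open, because the closure of $I(\mathbb Q)$ in $I(\mathbb Q_p)$ is open by unirationality. On a dense subset of $Y_0$, the map $\theta$ takes values in $xG(\mathbb A_f^p)$. By continuity, $\theta(Y_0)$ lies in the closed subset $\mathrm{Sh}(\mathbb C_p)$, and in the fibre through $x$. ∎

An automorphic bundle is Hecke-equivariantly trivial on a fibre of $\pi_{\rm HT}$. So, for each $g_p\in G(\mathbb Q_p)$, evaluation along $y\mapsto\theta(y)g_p$ maps a space of modular forms $\mathcal H$-linearly to a finite sum of copies of $C(Y_0/K^p,\mathbb C_p)\subset C(Y,\mathbb C_p)$.

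These maps are jointly injective, since $G(\mathbb A_f)$-orbits are Zariski dense by real approximation. Spaces of modular forms are finite-dimensional, so they carry the induced topology. This proves $\mathcal M(G)\preceq\mathcal A(I)$.

### 5.3. End of the proof in Hodge type

Scholze's theorem [Sc, Theorem 4.3.1] says that $\widetilde H_c(G)\preceq\mathcal M(G)$. In fact, cusp forms of scalar weight suffice. This completes (4) in Hodge type.

Scholze writes the theorem for subgroups of $\mathrm{Sp}_{2g}$. His proof also covers subgroups of $\mathrm{GSp}_{2g}$. Its geometric steps take place on connected components. Its Hecke equivariance comes from that of $\pi_{\rm HT}$ and of $\omega\cong\pi_{\rm HT}^*\mathcal O(1)$, which hold for all of $\mathrm{GSp}_{2g}(\mathbb A_f^p)$ [Sc, Theorem 3.3.18]. For Siegel varieties, the next section gives an independent proof.

## 6. Abelian type

Assume (U). It remains to prove $\widetilde H_c(G)\preceq\mathcal A(I)$. We show that cusp functions attain their maximum on basic fibres.

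Let $d=\dim\mathrm{Sh}=\dim\mathrm{Fl}$. Let $j:\mathcal X\hookrightarrow\mathcal X^*$ be the Shimura variety over $\mathbb C_p$ and its minimal compactification, at tame level $K^p$ and infinite level at $p$. Put $\mathcal F=j_!(\mathcal O^+/p^n)$. We use the following known results.

**(a)** The space $\mathcal X^*$ is perfectoid, with Zariski closed boundary. The map $\pi_{\rm HT}$ extends to it. The variety $\mathrm{Fl}$ has a basis of affinoids $U$ for which $V=\pi_{\rm HT}^{-1}(U)$ is affinoid perfectoid. See [HJ, Theorem 1.5] and [BP, §4.4].

**(b)** The natural map $\widetilde H^i_c(\mathbb Z/p^n)\otimes\mathcal O_{\mathbb C_p}\to H^i(\mathcal X^*,\mathcal F)$ is an almost isomorphism. The sheaf $\mathcal F$ is almost acyclic on each such $V$. Its sections there are almost $\mathcal I^+(V)/p^n$, where $\mathcal I^+\subset\mathcal O^+$ is the ideal of the boundary. See [Sc, §4.2] and [HJ, §5].

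**(c)** The nonbasic Newton strata of $\mathrm{Fl}$ are partially proper of dimension less than $d$ [CFS, §5].

The closure of a Shilov point of $U$ has dimension $d$. So (c) shows that the finitely many Shilov points of $U$ are basic.

**Lemma 6.1.** Let $0\ne f\in\mathcal O(V)$ vanish on the boundary. Then $|f|$ attains its maximum above a Shilov point of $U$.

*Proof.* Write $\widetilde{\mathcal O}(N)=\mathcal O^+(N)/\mathfrak m_{\mathbb C_p}\mathcal O^+(N)$, and put $A=\widetilde{\mathcal O}(U)$ and $B=\widetilde{\mathcal O}(V)$.

The map $\pi_{\rm HT}$ satisfies the valuative criterion of properness, because $\mathcal X^*$ is a limit of proper spaces. So $\mathcal O^+(V)$ is the integral closure of the ring generated by $\mathcal O^+(U)$ and the topologically nilpotent elements. Hence $B$ is integral over $A$.

On a quasi-compact open subset of $\mathcal X$, any finite set of functions can be approximated, étale locally and to any precision, by functions of finite level. By a *chart* we mean an affinoid, étale over a finite level, that carries these approximations and whose pullback to $\mathcal X$ has the given open subset as its image.

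Using a chart for a nonempty set $\{|f|\ge\epsilon\}$, we may scale $f$ to have maximum $1$. Put $W=\{|f|=1\}\subset\mathcal X$.

Choose a chart $W'$ for $W$ that approximates lifts of generators of $A$. Specialization to $\operatorname{Spec}A$ then factors through $\operatorname{Spec}\widetilde{\mathcal O}(W')$. Among the Shilov points of $W'$, choose one whose image $\mathfrak q\in\operatorname{Spec}A$ has closure of largest dimension. Lift it to infinite level, and let $x\in W$ be the resulting rank-one point.

The residue field $\widetilde\kappa(x)$ of the valuation at $x$ has transcendence degree $d$ over $\overline{\mathbb F}_p$. We claim that it is algebraic over $\kappa(\mathfrak q)$. The claim makes $\mathfrak q$ a generic point of $\operatorname{Spec}A$. Then $\pi_{\rm HT}(x)$ is a Shilov point, as required.

The map $W\to\operatorname{Spec}B[1/f]$ is surjective. So, by the choice of $\mathfrak q$, every prime of $R=B[1/f]\otimes_AA_{\mathfrak q}$ lies above $\mathfrak q$. By integrality, the reduced ring $R$ has dimension zero.

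Its localization $R_x$ at the prime defined by $x$ is thus a field, algebraic over $\kappa(\mathfrak q)$, and is obtained by inverting idempotents. Therefore
$$R_x=\varinjlim_N\widetilde{\mathcal O}(N).$$
Here $N$ runs over the open and closed neighbourhoods of $x$ in the sets $W\cap\{|a|=1\}$, for $a\in\mathcal O^+(U)$ with reduction outside $\mathfrak q$.

Let $g\in\mathcal O(V)$ satisfy $g(x)\ne0$. Refine $W'$ so that it also approximates $g$, with error less than $|g(x)|$. Each $N$ corresponds to a union of connected components of a formal open subset of $W'$, since the maps in the tower are finite étale.

So $\sup_N|g|$ is the absolute value of the approximation at one of the finitely many Shilov points of $W'$. It is therefore eventually constant, say equal to $|c|$ with $c\in\mathbb C_p^\times$.

The reduction of $g/c$ is then a nonzero element of the field $R_x$. Thus $|g(x)|=|c|$, and the residue of $g/c$ at $x$ lies in $R_x$. Quotients of such functions are dense in the completed residue field of $x$. Hence $\widetilde\kappa(x)=R_x$, which proves the claim. ∎

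Let $f\in\mathcal I^+(V)$. By (U), its restrictions to geometric fibres over the Shilov points of $U$ are finitely many continuous functions on $Y$. Modulo $p^n$, they are all invariant under one open subgroup $K\subset I(\mathbb Q_p)$.

For $t\in J(K,n)$ we therefore have $|tf|\le|p^n|$ on those fibres. Lemma 6.1 gives the same bound on all of $V$. By (b), the map
$$\varinjlim_J(\pi_{{\rm HT}*}\mathcal F)[J]\longrightarrow\pi_{{\rm HT}*}\mathcal F$$
is thus an almost isomorphism. Here $J$ runs over the ideals $J(K,n)$, and $[J]$ denotes the subsheaf killed by $J$.

The higher direct images of $\mathcal F$ are almost zero, and cohomology on $\mathrm{Fl}$ commutes with filtered colimits. So, for each $c\in\widetilde H^i_c(\mathbb Z/p^n)$, some $J$ satisfies $p^{1/2}(Jc\otimes1)=0$. This forces $Jc=0$, and Theorem B is proved. ∎

## 7. Congruences and Galois representations

Let $G$ be definite or as in Theorem B. Let $\lambda_i$ run through the spherical eigensystems of $\mathrm{St}(G)$. Theorems A and B give a closed embedding
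$$\mathbb T^S\hookrightarrow\prod_i\overline{\mathbb Q}_p.\tag{5}$$

**Corollary 7.1.** The ring $\mathbb T^S$ is reduced and $p$-torsion-free. Each of its open maximal ideals is the kernel of the reduction of some $\lambda_i$.

*Proof.* The first statement follows from (5). A commutative profinite ring is a product of local rings, indexed by its open maximal ideals. By (5), the idempotent of each factor has value $1$ under some $\lambda_i$. ∎

Suppose the mod $p$ theorems of [TY] and [Re] also apply. Then the eigensystems on an Ekedahl–Oort stratum are exactly those of mod $p$ completed cohomology, and all of them lift to cusp forms that are Steinberg at $p$.

We use the following input, from Theorem A of each of [KS1] and [KS2].

> Let $\pi$ be a cohomological cuspidal representation of $H(\mathbb A_F)$ that is a twist of Steinberg at some finite place. For $\mathrm{GSO}_{2n}$, assume that its infinitesimal character stays regular under the standard representation. Then, for every $p$, it has a continuous $\widehat H(\overline{\mathbb Q}_p)$-valued Galois representation. This representation is unramified and matches the normalized Satake parameters away from $2$, $p$, and the rational primes at which $F$ or $\pi$ ramifies.

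The Steinberg place is allowed to lie above $p$. The regularity condition excludes finitely many hyperplanes, which we include in the definition of "generic".

**Proof of Theorem C.** Let $\Gamma$ be the Galois group of the maximal extension of $F$ unramified outside $S$. Apply Corollary 4.2, pull back to $H$ if $G$ is adjoint, and apply the theorem of Kret–Shin. This gives a representation $\rho_i:\Gamma\to\widehat H(\overline{\mathbb Q}_p)$ for every $\lambda_i$.

Suppose first that $k=\overline{\mathbb F}_p$. Choose $\lambda_i$ by Corollary 7.1. Conjugate $\rho_i$ into $\widehat H(\overline{\mathbb Z}_p)$ [BHKT, Theorem 4.8] and reduce it. Applying an automorphism of $\overline{\mathbb F}_p$ gives $\rho_\lambda$.

Now let $k=\overline{\mathbb Q}_p$. For each algebraic representation $r$ of $\widehat H$, the normalized Satake isomorphism gives $T_{v,r}\in\mathcal H^S$ with eigenvalue $\operatorname{tr}r(c_v)$. The continuous function
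$$\theta_r=(\operatorname{tr}r\circ\rho_i)_i:\Gamma\longrightarrow\prod_i\overline{\mathbb Q}_p$$
sends $\mathrm{Frob}_v$ to $T_{v,r}$. By Chebotarev's theorem and (5), it is a continuous function $\Gamma\to\mathbb T^S$.

Choose a minimal prime $\mathfrak q\subset\ker\lambda$. Since (5) is injective, some prime $\mathfrak P$ of the product lies above $\mathfrak q$. Let $\Omega$ be its residue field. The $\rho_i$ give an abstract homomorphism $\rho_\Omega:\Gamma\to\widehat H(\Omega)$, whose traces lie in $\mathbb T^S/\mathfrak q$.

By Chevalley's extension theorem, $\lambda$ extends to a place $\widetilde\lambda:\mathcal O_\Omega\to\overline{\mathbb Q}_p$. Here $\mathcal O_\Omega$ is a valuation ring of $\Omega$ containing $\mathbb T^S/\mathfrak q$ and $\mathbb Q$.

Fix a faithful representation $r_0$. By the theorems of Procesi and Vinberg [Vi], each ring $\mathbb Q[\widehat H^m]^{\widehat H}$ is integral over the subring generated by the $r_0$-traces of words. Since $\mathcal O_\Omega$ is integrally closed, the $\widehat H$-pseudocharacter of $\rho_\Omega$ takes values in $\mathcal O_\Omega$.

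Compose this pseudocharacter with $\widetilde\lambda$. By V. Lafforgue's theorem (see [BHKT, Theorem 4.5]), the result is the pseudocharacter of a completely reducible homomorphism $\rho_\lambda:\Gamma\to\widehat H(\overline{\mathbb Q}_p)$. By construction,
$$\operatorname{tr}r\circ\rho_\lambda=\lambda\circ\theta_r\quad\text{for all }r.$$
This gives the required Frobenius classes.

Finally, $r_0\circ\rho_\lambda$ is semisimple with continuous trace. The trace form on the algebra spanned by its image is nondegenerate, so its matrix entries are continuous. Hence $\rho_\lambda$ is continuous. ∎

**Proof of Corollary D.** After shrinking $K^p$, we must show that each listed eigensystem extends continuously to $\mathbb T^S$.

For definite groups and holomorphic forms, this follows from the definitions and Theorem B. For cohomological cuspidal representations, it follows from Lemma 5.1. For mod $p$ compactly supported cohomology, it follows from the Hochschild–Serre spectral sequence.

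For ordinary mod $p$ cohomology, use Poincaré duality. Transposition $[K^pgK^p]\mapsto[K^pg^{-1}K^p]$ is continuous for the $\mathcal A(I)$-topology, because $C(Y/K,\mathbb Z/p^n)$ is self-dual for small $K$. ∎
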